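\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}

\newcommand{\p}{\partial}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Tors}{\operatorname{Tors}}
\renewcommand{\phi}{\varphi}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\title{Torsion growth and $L^2$-torsion of aspherical complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
A conjecture of L\"uck predicts that the $L^2$-torsion of an $L^2$-acyclic residually finite group with a finite classifying space is the alternating sum of the growth rates of torsion in the homology of its finite index subgroups. We show that this is false, even for fundamental groups of compact nonpositively curved cube complexes, and that the growth rates depend on the chain of subgroups. We also give a group with non-zero $L^2$-torsion whose torsion growth vanishes in all degrees along a residual chain.
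\end{abstract}
\maketitle

\section{Introduction}
Let $X$ be a connected finite cell complex with fundamental group $G$. A \emph{residual chain} in $G$ is a decreasing sequence of normal subgroups $G_i$ of finite index with trivial intersection. It determines a tower of finite covers $X_i\to X$, and the torsion in their homology is measured by the numbers
\[
\tau_k(X_i)\;=\;\ln|\Tors H_k(X_i;\Z)|.
\]
Suppose that $G$ has such a chain and that $X$ is $L^2$-acyclic, meaning that the $L^2$-Betti numbers of its universal cover vanish. The Fuglede--Kadison determinants of the cellular boundary operators of that cover then define the $L^2$-torsion $\rho^{(2)}(X)=\sum\,(-1)^{k+1}\ln\det\p_k$, which is a homotopy invariant of $X$. L\"uck \cite[Conjecture 1.11]{lueck:growth} conjectured that, for every residual chain,
\begin{equation}\label{E:conj}
\lim_{i\to\infty}\;\sum_k\,(-1)^k\,\frac{\tau_k(X_i)}{[G:G_i]}\;=\;\rho^{(2)}(X);
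\end{equation}
see also Hughes and L\"uck \cite[Conjecture 1.2]{hughes-lueck}.

This paper is concerned with aspherical $X$, for which \eqref{E:conj} is a statement about the group $G$. For arithmetic groups it is closely related to the conjecture of Bergeron and Venkatesh \cite{bv}. It has been proved for closed aspherical manifolds whose fundamental group has a non-trivial elementary amenable normal subgroup \cite{lueck:growth}, for right-angled Artin groups \cite{okun-schreve}, and for handlebody groups and many mapping tori of polynomially growing automorphisms; see \cite{hughes-lueck} and the references there. Kammeyer \cite{kammeyer}, using a theorem of Boschheidgen, recently found an element in the group ring of the Heisenberg group whose Fuglede--Kadison determinant is not the limit of its normalized determinants along a residual chain. This yields complexes for which the approximation of $L^2$-torsion fails. As he points out, it does not give an aspherical example: both sides of \eqref{E:conj} vanish for the Heisenberg group itself.

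We show that \eqref{E:conj} fails for aspherical complexes, and that its left hand side is not an invariant of the group.

\begin{theorem}\label{T:one}
For every $d\ge 2$ there is a compact nonpositively curved cube complex $X$ which is $L^2$-acyclic, has $\rho^{(2)}(X)=(-1)^d\ln 2$, and whose fundamental group $G$ admits
\begin{enumerate}
\item a residual chain with $\;\lim\,\tau_d(X_i)/[G:G_i]=\ln 2$, and
\item for every $\varepsilon>0$, a residual chain with $\;\limsup\,\tau_d(X_i)/[G:G_i]\le\varepsilon$.
\end{enumerate}
Along each of these chains, $\tau_k(X_i)/[G:G_i]\to 0$ for all $k\ne d$.
\end{theorem}

If the curvature condition is dropped, the growth can be made to vanish altogether.

\begin{theorem}\label{T:two}
For every $d\ge 2$ there is a finite aspherical complex $X$ which is $L^2$-acyclic, has $\rho^{(2)}(X)=(-1)^d\ln 2$, and whose fundamental group $G$ admits a residual chain with $\tau_k(X_i)/[G:G_i]\to 0$ for all $k$.
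\end{theorem}

Both theorems rest on a construction which converts a pair of complexes into a single aspherical complex with the same torsion invariants. Let $(B,L)$ be a finite simplicial pair and $H=\pi_1(B)$. Write $\tilde B$ for the universal cover of $B$, and $B_i$ for the cover corresponding to a subgroup $H_i$. The preimages of $L$ in these covers will be called $\tilde L$ and $L_i$. The invariants $\tau_k(B_i,L_i)$ and $\rho^{(2)}(B,L)$ are defined using the relative chain complexes of $(B_i,L_i)$ and $(\tilde B,\tilde L)$.

\begin{theorem}\label{T:three}
Let $(B,L)$ be a finite simplicial pair such that $B$ is connected and aspherical, $H=\pi_1(B)$ is residually finite, and $L$ is a flag complex. Then there is a finite aspherical complex $X$, with fundamental group $G$, which has the following properties.
\begin{enumerate}
\item For every residual chain $H_i$ in $H$ there is a residual chain $G_i$ in $G$ such that, for all $k$,
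\[
\lim_{i\to\infty}\;\left(\frac{\tau_k(X_i)}{[G:G_i]}\,-\,\frac{\tau_k(B_i,L_i)}{[H:H_i]}\right)\;=\;0.
\]
\item If $(B,L)$ is $L^2$-acyclic then so is $X$, and $\rho^{(2)}(X)=\rho^{(2)}(B,L)$.
\item If $H$ is free then $X$ is homotopy equivalent to a compact nonpositively curved cube complex.
\end{enumerate}
\end{theorem}

For trivial $H$, the group $G$ is the right-angled Artin group of $L$, whose torsion growth and $L^2$-torsion were computed by Okun and Schreve \cite{okun-schreve}, following the work of Avramidi, Okun and Schreve \cite{aos}. We use the same decomposition as in those calculations, into a part made of tori and a part that sees only the topology of $L$.

Theorem \ref{T:three} is proved in Section \ref{S:model}, by computing the Alexander polynomials of certain infinite cyclic covers. Theorems \ref{T:one} and \ref{T:two} are deduced from it in Section \ref{S:torsion}. Section \ref{S:examples} gives further examples, including one in which the two sides of \eqref{E:conj} have opposite signs.

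Our complexes are homotopy equivalent to compact aspherical manifolds with boundary. We do not settle \eqref{E:conj} for closed aspherical manifolds, and our results have no bearing on the conjecture of Bergeron and Venkatesh.


\section{The aspherical model}\label{S:model}
Throughout this section, $(B,L)$ is as in Theorem \ref{T:three}. The complexes $\tilde L$ and $L_i$ are flag because they cover a flag complex.


\subsection{The group and its classifying space}\label{S:group}
Let $A(\tilde L)$ be the right-angled Artin group of $\tilde L$. It has one generator for each vertex, and two generators commute if the vertices are adjacent. The group $H$ permutes the generators, and we set
\[
G\;=\;A(\tilde L)\rtimes H.
\]
This is a graph-wreath product in the sense of Kropholler and Martino \cite{km}.

Let $\T=\R/\Z$. We view a simplex $\sigma$ of $\tilde L$ as a set of vertices, allowing $\sigma=\emptyset$, and associate with it the torus $\T^{\sigma}$. The union of these tori, glued along coordinate subtori, is the Salvetti complex $S$. It is a classifying space for $A(\tilde L)$ because $\tilde L$ is flag \cite{charney-davis}. The group $H$ acts on $S$ fixing the base point.

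\begin{lemma}\label{L:model}
Let $E$ be a contractible free $H$-complex. Suppose that to each vertex $w$ of $\tilde L$ is assigned a subcomplex $D_w\subset E$, so that $D_{hw}=hD_w$ and $D_{\sigma}=\bigcap_{w\in\sigma}D_w$ is non-empty and contractible for every non-empty simplex $\sigma$. Put $D_{\emptyset}=E$ and
\[
Z\;=\;\bigcup_{\sigma}\;D_{\sigma}\times\T^{\sigma}\;\subset\;E\times S.
\]
Then $Z/H$ is a classifying space for $G$, and the inclusion of $E/H$ induces the inclusion $H\subset G$.
\end{lemma}

\begin{proof}
Let $\p\T^{\sigma}$ be the union of the proper coordinate subtori of $\T^{\sigma}$. The complex $S$ is built from a point by attaching the tori $\T^{\sigma}$ along $\p\T^{\sigma}$ in order of increasing dimension. The complex $Z$ is built from $E$ by attaching the products $D_{\sigma}\times\T^{\sigma}$ along $D_{\sigma}\times\p\T^{\sigma}$ in the same order. By the gluing lemma and induction, the projection $Z\to S$ is a homotopy equivalence. Hence so is the inclusion $Z\subset E\times S$ and, the actions being free, the inclusion $Z/H\subset E\times_H S$. The latter space is aspherical with fundamental group $A(\tilde L)\rtimes H$.
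\end{proof}

Apply the lemma with $E$ the barycentric subdivision of $\tilde B$, and $D_w$ the closed star of $w$ in the barycentric subdivision of $\tilde L$. Each $D_{\sigma}$ with $\sigma\neq\emptyset$ is then a cone with apex at the barycenter of $\sigma$. We obtain a finite aspherical complex
\begin{equation}\label{E:split}
X\;=\;Z/H\;=\;B\,\cup_L\,Y,
\end{equation}
where $Y$ is the image of the products $D_{\sigma}\times\T^{\sigma}$ with $\sigma\ne\emptyset$.

The complex $Y$ projects to $L$. Over the interior of a simplex $s=(\sigma_0\subset\ldots\subset\sigma_j)$ of the barycentric subdivision, the fiber of this projection is $\T^{\sigma_0}$. Therefore, $Y$ is built from the empty set by attaching finitely many pieces
\begin{equation}\label{E:piece}
(s,\p s)\times\T^{\sigma},\qquad\sigma\ne\emptyset.
\end{equation}
The fundamental group of each of these tori injects into $G$, as a standard abelian subgroup of $A(\tilde L)$.

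\begin{lemma}\label{L:rf}
Let $H_i$ be a residual chain in $H$, and let $P_i$ be the kernel of the natural map $G\to A(L_i)\rtimes(H/H_i)$. Then the subgroups $P_i$ decrease, have trivial intersection, and the groups $G/P_i$ are residually finite.
\end{lemma}

\begin{proof}
The first claim is clear, and the last holds because finitely generated right-angled Artin groups are residually finite. An element outside $A(\tilde L)$ survives in some $H/H_i$. A non-trivial element of $A(\tilde L)$ is a word in a finite set $U$ of vertices. Only finitely many elements of $H$ move a vertex of $U$ to within distance one of $U$. For large $i$, the full subcomplex spanned by $U$ therefore maps isomorphically onto a full subcomplex of $L_i$. The Artin group of the latter is a retract of $A(L_i)$, so our element survives.
\end{proof}


\subsection{Infinite cyclic covers}
Let $\Lambda=\Z[t,t^{-1}]$. Given a finitely generated $\Lambda$-module $M$, let $\Delta(M)\in\Lambda$ be the order of its $\Lambda$-torsion submodule, also known as the first non-zero Alexander polynomial of $M$. It is defined up to a unit, and the exponent of a prime element $q\in\Lambda$ in $\Delta(M)$ is the length of the torsion submodule of the localization $M_{(q)}$. The logarithmic Mahler measure
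\[
m(\Delta)\;=\;\int_0^1\ln|\Delta(e^{2\pi\sqrt{-1}\,x})|\,dx
\]
is additive under multiplication and vanishes on cyclotomic polynomials. We will use the following theorem of L\^e \cite{le} and Raimbault \cite{raimbault}.

\begin{proposition}\label{P:mahler}
Let $C_*$ be a bounded complex of finitely generated free $\Lambda$-modules. Then, for every $k$,
\[
\lim_{n\to\infty}\;\frac1n\,\ln\big|\Tors H_k\big(C_*/(t^n-1)\,C_*\big)\big|\;=\;m\big(\Delta(H_k(C_*))\big).
\]
\end{proposition}

Adding up the torus coordinates, as in Bestvina and Brady \cite{bb}, defines a map $\phi:X\to\T$ which is zero on $B$. The induced homomorphism $\phi:G\to\Z$ sends $H$ to zero and each generator of $A(\tilde L)$ to one. In particular, it vanishes on $P_i$.

\begin{proposition}\label{P:cyclic}
Let $K$ be a normal subgroup of finite index in $G$ with $K\cap H=H_i$. Put $K(n)=K\cap\phi^{-1}(n\Z)$, and let $X(n)\to X$ be the corresponding cover. Then, for every $k$,
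\[
\lim_{n\to\infty}\;\frac{\tau_k(X(n))}{[G:K(n)]}\;=\;\frac{\tau_k(B_i,L_i)}{[H:H_i]}.
\]
\end{proposition}

\begin{proof}
Let $\hat X\to X$ be the regular cover, possibly disconnected, associated with the homomorphism $G\to G/K\times\Z$ whose second component is $\phi$. The generator $t$ of $\Z$ makes $C_*(\hat X)$ into a finite free complex over $\Lambda$. Let $\hat Y\subset\hat X$ be the preimage of $Y$.

Consider one of the tori $\T^{\sigma}$ in \eqref{E:piece}, and put $e=[G:K]$. Since $\sigma\ne\emptyset$, we can rotate one coordinate circle of $\T^{\sigma}$ through $e$ full turns. The loop traced out by a point has image $(1,e)$ in $G/K\times\Z$. This rotation therefore lifts to a homotopy between the identity and $t^e$ on the preimage of $\T^{\sigma}$ in $\hat X$. It follows that $t^e-1$ annihilates the relative homology of the preimage of each piece \eqref{E:piece}. By the long exact sequences, some power of $t^e-1$ annihilates $H_*(\hat Y)$.

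The preimage of $B$ in $\hat X$ consists of $c=[G:K]/[H:H_i]$ copies of $B_i\times\Z$. Excision applied to \eqref{E:split} gives
\[
H_k(\hat X,\hat Y)\;=\;H_k(B_i,L_i)^{\oplus c}\otimes_{\Z}\Lambda.
\]
The map $H_k(\hat X)\to H_k(\hat X,\hat Y)$ becomes an isomorphism after localization at any prime element of $\Lambda$ not dividing $t^e-1$. Hence $\Delta(H_k(\hat X))$ is the integer $|\Tors H_k(B_i,L_i)|^c$ times a product of cyclotomic polynomials, and its Mahler measure is $c\cdot\tau_k(B_i,L_i)$.

Finally, $\hat X/t^n$ is a cover of $X$ of degree $n\,[G:K]$, each component of which is a copy of $X(n)$. Thus $\tau_k(X(n))/[G:K(n)]=\tau_k(\hat X/t^n)/(n\,[G:K])$, and the claim follows from Proposition \ref{P:mahler}.
\end{proof}


\subsection{Nonpositive curvature}
When $H$ is free, Lemma \ref{L:model} provides a second classifying space for $G$.

\begin{proposition}\label{P:cube}
If $H$ is free then $G$ is the fundamental group of a compact nonpositively curved cube complex.
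\end{proposition}

\begin{proof}
Let $E$ be the Cayley tree of $H$. Since $H$ acts freely and cocompactly on $\tilde L$, there are an equivariant map $v$ from the vertices of $\tilde L$ to those of $E$, and an integer $R$, such that adjacent vertices are mapped to within distance $R$ of each other. Let $D_w$ be the ball of radius $R$ about $v(w)$. For a non-empty simplex $\sigma$, the intersection $D_{\sigma}$ contains $v(w)$ for all $w\in\sigma$, so it is a non-empty finite tree. By Lemma \ref{L:model}, the compact cube complex $Z/H$ has fundamental group $G$.

It remains to check Gromov's link condition. The vertices of $Z$ are the vertices $y$ of $E$. The link of $y$ has one vertex for each edge of $E$ at $y$, and two vertices $w^{\pm}$ for each $w$ with $y\in D_w$. A set of pairwise adjacent vertices of this link contains at most one edge of $E$, and at most one of $w^+$ and $w^-$ for each $w$. The vertices $w$ which occur are pairwise adjacent in $\tilde L$, hence span a simplex $\sigma$. The edge of $E$, if present, lies in $D_w$ for each $w\in\sigma$, hence in $D_{\sigma}$. So the set spans a simplex coming from $D_{\sigma}\times\T^{\sigma}$, and the link is flag.
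\end{proof}


\subsection{Proof of Theorem \ref{T:three}}
Let $X$ be the complex \eqref{E:split}. Part (3) follows from Proposition \ref{P:cube}.

To prove (1), enumerate the non-trivial elements $g_1,g_2,\ldots$ of $G$, and set $G_0=G$. Suppose that we have constructed a normal subgroup $G_{i-1}$ of finite index which contains $P_i$. Since $G/P_i$ is residually finite, there is a normal subgroup $K$ of finite index in $G$ such that
\[
P_i\;\subset\;K\;\subset\;G_{i-1}\cap\big(A(\tilde L)\rtimes H_i\big),
\]
and $K$ omits those of $g_1,\ldots,g_i$ which are not in $P_i$. Note that $K\cap H=H_i$. Using Proposition \ref{P:cyclic}, put $G_i=K(n)$ with $n$ so large that
\[
\left|\frac{\tau_k(X_i)}{[G:G_i]}-\frac{\tau_k(B_i,L_i)}{[H:H_i]}\right|\;\le\;\frac1i\qquad\text{for all }k.
\]
The subgroup $G_i$ is normal and contains $P_i\supset P_{i+1}$, so the induction continues. The intersection of the $G_i$ is trivial by Lemma \ref{L:rf}.

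For (2) we use the standard properties of $L^2$-torsion in \cite[Chapters 3 and 13]{lueck:book}. Over a residually finite group, all finite free integral chain complexes are of determinant class. For $L^2$-acyclic complexes, the $L^2$-torsion is invariant under chain homotopy equivalence and under induction from a subgroup, and is additive in based short exact sequences. A torus of positive dimension is $L^2$-acyclic with zero $L^2$-torsion.

Let $\tilde Y$ be the preimage of $Y$ in the universal cover $\tilde X$. The pieces \eqref{E:piece} filter $C_*(\tilde Y)$, and each quotient is, up to a shift of degree, induced from the chain complex of the universal cover of $\T^{\sigma}$. Hence $C_*(\tilde Y)$ is $L^2$-acyclic with zero $L^2$-torsion. The complex $C_*(\tilde X,\tilde Y)$ is induced from $C_*(\tilde B,\tilde L)$ by the inclusion $H\subset G$, and (2) follows by additivity.


\section{The torsion calculation}\label{S:torsion}
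Let $H$ be a residually finite group with a finite classifying space, generated by two elements $a$ and $b$ of infinite order. We will apply Theorem \ref{T:three} to a pair whose only differential is
\begin{equation}\label{E:f}
f\;=\;(1-b)\,(1-2a)\,(1-b)\;\in\;\Z[H].
\end{equation}
Each factor of $f$ is induced from an infinite cyclic subgroup, so it is injective on $\ell^2(H)$ and its Fuglede--Kadison determinant is given by its Mahler measure. By multiplicativity \cite[Theorem 3.14]{lueck:book}, $f$ is injective on $\ell^2(H)$ and $\det f=2$.


\subsection{Reduction to finite groups}
\begin{lemma}\label{L:realize}
Given $f_1,\ldots,f_r\in\Z[H]$ and integers $d_1,\ldots,d_r\ge 2$, there is a pair $(B,L)$ as in Theorem \ref{T:three} such that $C_*(\tilde B,\tilde L)$ is chain homotopy equivalent to the direct sum of the complexes $\Z[H]\to\Z[H]$, concentrated in degrees $d_j+1$ and $d_j$, whose differentials are right multiplication by $f_j$.
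\end{lemma}

\begin{proof}
Let $B'$ be a finite classifying space for $H$. The $H$-cover of $B'\vee S^{d_j-1}$ is homotopy equivalent to a wedge of spheres indexed by $H$, so the homology class $f_j\in\Z[H]$ is represented by a map of $S^{d_j-1}$ into this cover. Attach a $d_j$-cell to $B'\vee S^{d_j-1}$ along the projection of that map. Doing this for all $j$ gives a complex $L\supset B'$. The map collapsing the spheres extends to a retraction $L\to B'$, because $\tilde B'$ is contractible. Let $B$ be the mapping cylinder of this retraction. The inclusion $B'\subset L\subset B$ is a homotopy equivalence, hence $C_*(\tilde B,\tilde L)$ is equivalent to $C_*(\tilde L,\tilde B')$ shifted up by one. Now replace $(B,L)$ by a homotopy equivalent finite simplicial pair, and subdivide barycentrically to make $L$ flag.
\end{proof}

For a finite group $Q$ with a homomorphism $H\to Q$, define
\[
\gamma(Q)\;=\;\frac{1}{|Q|}\,\ln\big|\Tors\big(\Z[Q]/f\,\Z[Q]\big)\big|.
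\]
This number does not change when $Q$ is replaced by the image of $H$, since $\Z[Q]$ is free over the group ring of that image. Nor does it change when left multiplication by $f$ is replaced by right multiplication, since the bijection $g\mapsto g^{-1}$ turns one of these matrices into the transpose of the other.

\begin{proposition}\label{P:reduce}
For every $d\ge2$ there is a finite aspherical $L^2$-acyclic complex $X$ with $\rho^{(2)}(X)=(-1)^d\ln2$ such that, for every residual chain $H_i$ in $H$, the group $G=\pi_1(X)$ has a residual chain with
\[
\frac{\tau_d(X_i)}{[G:G_i]}-\gamma(H/H_i)\to0\qquad\text{and}\qquad\frac{\tau_k(X_i)}{[G:G_i]}\to0\quad\text{for }k\ne d.
\]
If $H$ is free, $X$ can be taken to be a nonpositively curved cube complex.
\end{proposition}

\begin{proof}
Apply Lemma \ref{L:realize} to the element \eqref{E:f} and the integer $d$. The resulting pair is $L^2$-acyclic with $\rho^{(2)}(B,L)=(-1)^d\ln\det f$. The group $H_d(B_i,L_i)$ is the cokernel of $f$ on $\Z[H/H_i]$, the group $H_{d+1}(B_i,L_i)$ is its kernel and hence torsion free, and the other homology groups vanish. Now use Theorem \ref{T:three}.
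\end{proof}


\subsection{An upper bound}
In a finite quotient, the factor $1-2a$ alone would contribute torsion $2^{\alpha}-1$ for each cycle of $a$, where $\alpha$ is the order of $a$. The outer factors of $f$ acquire a kernel, and although this kernel is small it can cut the cycles open. The following lemma makes this precise.

\begin{lemma}\label{L:bound}
Suppose that $b$ has odd order $\beta$ in $Q$, and let $P=\beta^{-1}(1+b+\ldots+b^{\beta-1})$. If the operator $(1-P)\,a$ is nilpotent on a subrepresentation of $\C[Q]$ of codimension $\varepsilon|Q|$, then
\[
\gamma(Q)\;\le\;\varepsilon\ln3\,+\,\frac{2\ln\beta}{\beta}.
\]
\end{lemma}

\begin{proof}
Let $D$ be the determinant of $1-2\,(1-P)\,a$ on $\C[Q]$. The matrix of this operator has entries in $\Z[1/\beta]$ and is congruent to the identity modulo $2$, so $D\ne0$. Its eigenvalues have absolute value at most $3$, because $P$ is an orthogonal projection, and all but at most $\varepsilon|Q|$ of them are equal to $1$. Thus $|D|\le3^{\varepsilon|Q|}$. The operator preserves $W=\ker P$ and induces the identity on $\C[Q]/W$, so $D$ is also the determinant of $(1-P)(1-2a)$ on $W$.

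The operator $1-b$ vanishes on the image of $P$ and preserves $W$, where its determinant is $\beta^{|Q|/\beta}$. Since $1-b=(1-b)(1-P)$, we see that $f$ vanishes on the image of $P$, preserves $W$, and has determinant $\beta^{2|Q|/\beta}D\ne0$ there. So $f$ is an integer matrix of rank $r=\dim W$, and $\beta^{2|Q|/\beta}D$ is the sum of its principal $r\times r$ minors. The order of the torsion in the cokernel of $f$ is the greatest common divisor of all its $r\times r$ minors. It is therefore at most $\beta^{2|Q|/\beta}|D|$.
\end{proof}

We will verify the hypothesis using finite Heisenberg groups. Weighted shifts which are nilpotent in the representations of these groups with faithful central character also underlie the results of Boschheidgen and Kammeyer; see \cite[Section 2]{kammeyer}. What we need in addition is that the nilpotence of $(1-P)\,a$ survives multiplication by an arbitrary finite $p$-group. Let $U(N)$ be the group of unipotent upper triangular $3\times3$ matrices over $\Z/N$, with standard generators $a$ and $b$.

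\begin{lemma}\label{L:heis}
Let $H$ be free on $a$ and $b$, let $p$ be an odd prime, and let $Q$ be a quotient of $H$ which is a finite $p$-group of exponent $e$. If $N$ is a power of $p$ and $N>e^2$, then
\[
\gamma(Q\times U(N))\;\le\;\frac{\ln3}{p}\,+\,\frac{2\ln N}{N}.
\]
\end{lemma}

\begin{proof}
The order of $b$ in $Q\times U(N)$ is $N$. In $U(N)$, the element $b$ and the central element $z=aba^{-1}b^{-1}$ generate a subgroup $(\Z/N)^2$. The regular representation of $U(N)$ is the sum of the representations $V_{\chi}$ induced from the characters $\chi$ of this subgroup. Each $V_{\chi}$ has a basis $v_j$, $j\in\Z/N$, with $av_j=v_{j+1}$ and $bv_j=\chi(b)\chi(z)^{-j}v_j$. For all but a proportion $1/p$ of the characters, $\zeta=\chi(z)^{-1}$ is a primitive $N$-th root of unity. By Lemma \ref{L:bound}, it is enough to show that $(1-P)\,a$ is nilpotent on $\C[Q]\otimes V_{\chi}$ for these characters.

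After shifting the indices we may assume that $bv_j=\zeta^jv_j$. Write $E_j=\C[Q]\otimes v_j$ and identify each $E_j$ with $\C[Q]$. The element $b$ acts on $E_j$ as $\zeta^jb$. Hence $P$ acts on $E_j$ as the projection onto the $\zeta^{-j}$-eigenspace of $b$ in $\C[Q]$. Since $b^e=1$ in $Q$, this projection is zero unless $j=\ell N/e$ for some $\ell$, in which case we call it $\pi_{\ell}$. The projections $\pi_1,\ldots,\pi_e$ are mutually orthogonal and add up to the identity.

Since $e$ divides $N/e$, we have $a^{N/e}=1$ in $Q$. It follows that $((1-P)\,a)^{N/e}$ maps $E_{(\ell-1)N/e}$ to $E_{\ell N/e}$ by the operator $1-\pi_{\ell}$. Therefore, $((1-P)\,a)^N$ acts on $E_0$ as
\[
(1-\pi_e)\cdots(1-\pi_1)\;=\;0.
\]
Every $E_j$ is carried into $E_0$ in fewer than $N$ steps, so $((1-P)\,a)^{2N}=0$.
\end{proof}


\subsection{Proof of Theorem \ref{T:one}}
Let $H$ be free on $a$ and $b$, and let $X$ be the cube complex of Proposition \ref{P:reduce}. We need residual chains in $H$ along which $\gamma(H/H_i)$ behaves as in (1) and (2). Fix an odd prime $p$ and a residual chain $K_i$ in $H$ consisting of subgroups of $p$-power index, which exists since free groups are residually $p$. In both cases we start with $H_0=H$, and construct $H_i$ from the finite group $Q=H/(K_i\cap H_{i-1})$.

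For (1), consider the endomorphism $(1-tb)(1-2a)(1-tb)$ of the free $\Lambda$-module $\Lambda[Q]$. If $\alpha_i$ is the order of $a$ in $Q$, its determinant is $\pm(2^{\alpha_i}-1)^{|Q|/\alpha_i}$ times a product of cyclotomic polynomials, and this determinant is the order of the cokernel. Map $H$ to $Q\times\Z/n$ by sending $a$ to $(a,0)$ and $b$ to $(b,1)$. Proposition \ref{P:mahler} shows that
\[
\lim_{n\to\infty}\;\gamma(Q\times\Z/n)\;=\;\frac{\ln(2^{\alpha_i}-1)}{\alpha_i}.
\]
Choose $n$ for which $\gamma(Q\times\Z/n)$ is within $1/i$ of this limit, and let $H_i$ be the kernel of $H\to Q\times\Z/n$. The $H_i$ form a residual chain and $\alpha_i\to\infty$, so $\gamma(H/H_i)\to\ln2$.

For (2), take $p\ge(\ln3)/\varepsilon$. By induction, $Q$ is a $p$-group. Let $H_i$ be the kernel of $H\to Q\times U(N)$, where $N\ge i$ is as in Lemma \ref{L:heis}. The $H_i$ form a residual chain of subgroups of $p$-power index, and $\limsup\gamma(H/H_i)\le\varepsilon$ by that lemma.


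\subsection{Proof of Theorem \ref{T:two}}
Let $\Phi$ be the automorphism $(u_0,u_1)\mapsto(u_1,u_0+u_1)$ of $\Z^2$. We will use the following classical property of the Fibonacci recurrence.

\begin{lemma}\label{L:fib}
For every $i\ge1$, each integer sequence with $u_{j+2}=u_{j+1}+u_j$ has a term divisible by $3^i$.
\end{lemma}

\begin{proof}
We have $\Phi^2=\Phi+1$ and $\Phi^n=F_n\Phi+F_{n-1}$, where $F_n$ are the Fibonacci numbers. In particular $\Phi^4=-(1-3\Phi^2)$, so $3$ divides $F_n$ only if $4$ divides $n$. If $3^s$ is the exact power of $3$ dividing $r$, the binomial theorem gives $(1-3\Phi^2)^r\equiv1-3r\Phi^2$ modulo $3^{s+2}$. Thus $3^{s+1}$ is the exact power of $3$ dividing $F_{4r}$, and the least $n>0$ with $3^i\mid F_n$ is $4\cdot3^{i-1}$. This $n$ is the length of the $\Phi$-orbit of $[0:1]$ in the projective line over $\Z/3^i$. That line has $4\cdot3^{i-1}$ points, so $\Phi$ acts on it transitively. Since $(u_0,u_1)$ is a multiple of a primitive vector, some $\Phi^j(u_0,u_1)=(u_j,u_{j+1})$ has first coordinate divisible by $3^i$.
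\end{proof}

Let $H=\Z^2\rtimes\Z$, where $\Z$ is generated by $a$, the elements $b_j=a^jba^{-j}$ satisfy $b_{j+2}=b_{j+1}b_j$, and $b_0$, $b_1$ form a basis of $\Z^2$. This is the fundamental group of a torus bundle over the circle. Let $n_i$ be the order of $\Phi$ modulo $3^i$. The kernels $H_i$ of the projections
\[
H\;\to\;Q_i=(\Z/3^i)^2\rtimes\Z/n_i
\]
form a residual chain, and $b$ has order $3^i$ in $Q_i$.

The regular representation of $Q_i$ is the sum of the representations induced from the characters $\chi$ of $(\Z/3^i)^2$. Each of these has a basis $v_j$, $j\in\Z/n_i$, with $av_j=v_{j+1}$ and $bv_j=\chi(b_{-j})v_j$. So $1-P$ kills $v_j$ if $\chi(b_{-j})=1$, and fixes it otherwise. Write $\chi(b_j)=\exp(2\pi\sqrt{-1}\,u_j/3^i)$ with $u_{j+2}=u_{j+1}+u_j$. By Lemma \ref{L:fib}, at least one $v_j$ is killed. Hence $(1-P)\,a$ is nilpotent on all of $\C[Q_i]$, and Lemma \ref{L:bound} gives
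\[
\gamma(Q_i)\;\le\;2\cdot3^{-i}\ln3^i\;\to\;0.
\]
Theorem \ref{T:two} now follows from Proposition \ref{P:reduce}.


\section{Discussion and examples}\label{S:examples}
In Theorems \ref{T:one} and \ref{T:two}, the left hand side of \eqref{E:conj} is no larger than the right hand side in absolute value. One might hope to save the conjecture as an inequality of this kind, or as a statement about signs. Neither holds for aspherical complexes.

\begin{example}
Let $H$ and $H_i$ be as in the proof of Theorem \ref{T:two}. Apply Lemma \ref{L:realize} to the element $f$ with $d_1=2$ and the element $2$ with $d_2=3$. The second summand has Fuglede--Kadison determinant $2$, and contributes $(\Z/2)^{[H:H_i]}$ to $H_3(B_i,L_i)$. Theorem \ref{T:three} gives an $L^2$-acyclic aspherical complex with $\rho^{(2)}(X)=0$ and a residual chain along which the left hand side of \eqref{E:conj} is $-\ln2$.
\end{example}

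\begin{example}
Add a second copy of $f$ in degree two to the previous example. Then $\rho^{(2)}(X)=\ln2$, while the left hand side of \eqref{E:conj} is still $-\ln2$.
\end{example}

\begin{example}
Let $H$ be the Heisenberg group and $H_i$ its congruence subgroup of level $3^i$. Kammeyer \cite{kammeyer} shows that $1-2a+2b$ has Fuglede--Kadison determinant $2$, and that its determinant on $\Z[H/H_i]$ is non-zero and at most $5^{[H:H_i]/3}$ in absolute value. Lemma \ref{L:realize} with $d_1=2$ and Theorem \ref{T:three} turn this element into an aspherical complex with $\rho^{(2)}(X)=\ln2$, and a residual chain along which the sums in \eqref{E:conj} have upper limit at most $\frac13\ln5$. More generally, Theorem \ref{T:three} shows that \eqref{E:conj} for aspherical complexes implies the same formula for every $L^2$-acyclic pair $(B,L)$ with $B$ aspherical and $\pi_1(B)$ residually finite.
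\end{example}


\end{document}
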